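\documentclass[11pt]{article}
\usepackage[leqno]{amsmath}
\usepackage{amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Hn}{\mathbb H^n}
\newcommand{\R}{\mathbb R}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\Sc}{Scal}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title{Rigidity of hyperbolic polytopes in all dimensions\\ via volume comparison}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a compact convex polytope in hyperbolic space of any dimension $n\ge3$ is determined by its combinatorial type and its dihedral angles, which may be obtuse. This answers Stoker's problem for hyperbolic polytopes. The proof rests on a sharp inequality: a Riemannian polytope with scalar curvature at least $-n(n-1)$, mean convex facets, and dihedral angles at most those of a hyperbolic polytope $Q$ of the same type has volume at least that of $Q$.

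\medskip
\noindent{\bf Mathematics Subject Classifications (2020):} 52B11, 52C25, 51M10, 53C23.
\end{abstract}

\section{Introduction}
A polytope in $\Hn$ is a compact intersection of finitely many half-spaces with non-empty interior. Its faces of codimension one are called facets. Two facets are adjacent if they share a face of codimension two, along which they form a dihedral angle in $(0,\pi)$. The hyperplanes of the facets cut off a pattern of round balls from the sphere at infinity. For $n=3$ this is a circle pattern whose exterior intersection angles are the dihedral angles~\cite[Chap.~13]{Th}.

Do the combinatorial type and the dihedral angles determine the polytope? Andreev~\cite{An} showed that they do in $\mathbb H^3$ when no angle is obtuse. Such polyhedra are trivalent, and trivalence alone is enough.

\begin{theorem}[Rivin-Hodgson~\cite{RH}]\label{T-RH}
Two combinatorially equivalent trivalent polytopes in $\mathbb H^3$ with equal dihedral angles are congruent.
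\end{theorem}

Zhou~\cite{Z1,Z2} used circle patterns and degree theory to produce polyhedra with obtuse angles, and took their uniqueness from Theorem~\ref{T-RH}. Once obtuse angles are allowed, however, every combinatorial type occurs, and the angles at a vertex no longer determine its link. The general question goes back to Stoker~\cite{St}; see also \cite[Question~1]{Sc} and \cite[Section~3]{Z2}. Schlenker~\cite{Sc} showed that the answer is negative in the sphere. In $\mathbb H^3$, infinitesimal and local rigidity are due to Mazzeo-Montcouquiol~\cite{MM}, Montcouquiol~\cite{Mo} and Weiss~\cite{We}, and Belletti~\cite{Be} derived global rigidity from a quantum volume conjecture. The ideal and hyperideal analogues were settled by Rivin~\cite{Ri} and Bao-Bonahon~\cite{BB}. For the Euclidean problem see Wang-Xie~\cite{WX} and Winter~\cite{Wi}. When $n\ge4$ there is a further obstacle to deformation arguments: the realizations of a combinatorial type can form a disconnected space~\cite{RG}.

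Our main result holds in every dimension.

\begin{theorem}\label{T-A}
Let $P$ and $Q$ be polytopes in $\Hn$, $n\ge3$. Every isomorphism of their face lattices which preserves the dihedral angles is induced by an isometry of $\Hn$.
\end{theorem}

We deduce it from the equality case of a comparison theorem. A \textbf{Riemannian polytope} is a compact convex $n$-dimensional polytope $P\subset\R^n$ with a smooth Riemannian metric $g$ defined near $P$. The sign of the mean curvature is such that the boundary of a Euclidean ball has positive mean curvature.

\begin{theorem}\label{T-B}
Let $Q$ be a polytope in $\Hn$, $n\ge3$, and let $(P,g)$ be a combinatorially equivalent Riemannian polytope. Assume the following conditions:
\begin{itemize}
\item[$\mathbf{(c1)}$] The scalar curvature of $g$ satisfies $\Sc\ge-n(n-1)$.
\item[$\mathbf{(c2)}$] Every facet of $P$ has non-negative mean curvature.
\item[$\mathbf{(c3)}$] At every point of a face of codimension two, the dihedral angle of $P$ is at most the corresponding angle of $Q$.
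\end{itemize}
Then $\Vol(P,g)\ge\Vol(Q)$.
\end{theorem}

\begin{remark}
Through the Klein model, Theorem~\ref{T-B} applies to hyperbolic $P$. Thus volume is a monotone function of the dihedral angles on each combinatorial class. Schl\"afli's formula gives this only along monotone paths of polytopes.
\end{remark}

\begin{remark}
Theorem~\ref{T-B} is a hyperbolic counterpart of Gromov's dihedral comparison problem~\cite{Gr} for Euclidean polytopes, studied by Li~\cite{Li}, Brendle~\cite{Br} and Wang-Xie-Yu~\cite{WXY}. It is also the analogue for polytopes of Schoen's conjecture~\cite{Sch} on closed hyperbolic manifolds, whose Ricci curvature version is due to Besson-Courtois-Gallot~\cite{BCG}. We use neither spinors nor minimal hypersurfaces.
\end{remark}

Here is an outline of the proof. For a map $\varphi:P\to\Hn$, let $w$ be the absolute value of its Jacobian and let $A$ be the orthogonal factor in the polar decomposition of $d\varphi$. We study the equation
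\begin{equation}\label{E-pde}
-\dv(wA)=w\,b(x,\varphi),
\end{equation}
where the force $b$ is minus the gradient of a convex function of $\varphi$. As in~\cite{Z1}, a degree argument on finite-dimensional configuration spaces yields a weak solution as a limit. We prove a weak form of the inequality
\[
4\Delta\sqrt w\ge\big(\Sc+n(n-1)+2(n-1)\log w+|b|^2-2\|d_xb\|_1\big)\sqrt w .
\]
Conditions $\mathbf{(c2)}$ and $\mathbf{(c3)}$ allow us to choose $b$, concentrated near $\partial P$, so that this forces the mean of $w$ to be at most $1$, up to a small error. Obtuse angles are handled by building $b$ from distances in a CAT(0) space containing $Q$.

Several ideas are borrowed. Testing a positive tensor against a solution of a Monge-Amp\`ere equation goes back to Gromov's proof of the isoperimetric inequality; we follow Serre~\cite{Se} and the Gaussian version of Cordero-Erausquin~\cite{CE}. The force plays the role of the potentials of Gromov~\cite{Gr} and Cecchini-Zeidler~\cite{CZ}, and its profile resembles the smoothing in~\cite{Br}. The CAT(0) space is a level set of cosmological time in the sense of Bonsante~\cite{Bo}.

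Section~\ref{S-2} constructs convex test functions on $\Hn$. Section~\ref{S-3} produces weak solutions of \eqref{E-pde} and proves the main estimate. Theorems~\ref{T-B} and~\ref{T-A} are proved in Sections~\ref{S-4} and~\ref{S-5}. Section~\ref{S-6} lists some questions, and the appendix states the results we quote.

\section{Preliminaries}\label{S-2}
Throughout, $n\ge3$, $\omega$ is the volume of the unit ball of $\R^n$, and $\log_y=\exp_y^{-1}$. For a linear map $L$ between Euclidean spaces, $|L|$ is the Hilbert-Schmidt norm and $\|L\|_1$ is the sum of the singular values. We write $\sigma_k$ for the elementary symmetric functions of the eigenvalues. To \textbf{mollify} on $\Hn$ means to average over isometries near the identity with a smooth probability density. This preserves convexity and Lipschitz bounds.

\subsection{Two lemmas}
\begin{lemma}\label{L-mass}
Let $u$ be smooth on a closed ball $D\subset\Hn$, with $S=\nabla^2u>0$. Put $t=|\nabla u|$, and suppose that $u=0$ and $t\ge s>0$ on $\partial D$. Then
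\[
\Gamma(s):=\int_{\{t<s\}}\det S-\omega s^n\ge0 .
\]
If moreover $\{t<s\}\subset B(y_0,r)$, where $r\le1$ and $B(y_0,4r)\subset D$, then
\[
\Gamma(s)\ge\frac12\int_{\{t<s\}}(s^2-t^2)\,\sigma_{n-2}(S)-C(n)s^nr^4 .
\]
\end{lemma}

\begin{proof}
We use the Newton tensors $T_{-1}=0$, $T_0=I$, $T_{k+1}=\sigma_{k+1}(S)I-ST_k$, as in Reilly~\cite{Re}. They are non-negative, $T_n=0$, and $\tr(ST_k)=(k+1)\sigma_{k+1}(S)$. In curvature $-1$ the Ricci identity gives $\dv T_k=(n-k)T_{k-1}\nabla u$. With $\nu=\nabla u/t$ and $h=h(t)$, it follows that
\[
\dv(hT_k\nabla u)=\big((k+1)h+th'\big)\sigma_{k+1}(S)-th'\,T_{k+1}(\nu,\nu)+(n-k)t^2h\,T_{k-1}(\nu,\nu).
\]
We integrate this over $\{0<t<s\}$ for two choices with $h(s)=0$.

First take $k=n-1$ and $h=(s^nt^{-n}-1)/n$. Then $nh+th'=-1$. Since $T_{n-1}$ is the cofactor matrix of $S$, the flux out of the minimum point of $u$ is $\omega s^n$. Hence
\[
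\Gamma(s)=\frac1n\int_{\{t<s\}}t^{2-n}(s^n-t^n)\,T_{n-2}(\nu,\nu)\ge0 .
\]
Next take $k=n-3$ and $h=\frac1n\int_t^s\tau^{1-n}(s^n-\tau^n)\,d\tau$. Then $(n-2)h+th'=-(s^2-t^2)/2$, and there is no flux out of the minimum point. Hence
\[
\Gamma(s)=\frac12\int_{\{t<s\}}(s^2-t^2)\sigma_{n-2}(S)-3\int_{\{t<s\}}t^2h\,T_{n-4}(\nu,\nu).
\]
The last term vanishes if $n=3$. Otherwise its integrand is at most $s^n\sigma_{n-4}(\mathrm{II})$, where $\mathrm{II}$ is the second fundamental form of the level sets of $u$. By convexity, $\{t<s\}$ lies in $K=\{u\le\min u+2sr\}$. Following $-\nabla u$, we see that $K$ lies within distance $3r$ of $y_0$. In the Klein model centered at $y_0$ the level sets are Euclidean convex, with comparable curvatures. The Euclidean integral of $\sigma_{n-4}(\mathrm{II})$ over $K$ is a constant multiple of the fourth intrinsic volume of $K$, which is $O(r^4)$.
\end{proof}

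\begin{lemma}\label{L-alg}
There is $C_0=C_0(n)$ such that, for symmetric matrices $M>0$ and $B\ge0$ with $|B|\le1/C_0$,
\[
\sigma_2(M)+\min\{\tr MB,1\}\ge\tbinom n2+(n-1)\log\det M+\tr B-C_0|B|^2 .
\]
\end{lemma}

\begin{proof}
If $\mu_a$ are the eigenvalues of $M$, then
\[
\sigma_2(M)-\tbinom n2-(n-1)\log\det M=\sum_{a<b}\big(\mu_a\mu_b-1-\log\mu_a\mu_b\big).
\]
As $n\ge3$, the numbers $\log\mu_a$ are linear functions of the numbers $\log\mu_a\mu_b$. So the sum is at least $c\min\{|M-I|^2,1\}$. If $|M-I|\ge1$, this exceeds $\tr B$. Otherwise $1\ge\tr MB\ge\tr B-|M-I||B|$, and we complete the square.
\end{proof}

\subsection{Convex functions adapted to a measure}
Fix a small scale $\rho>0$ and put $\ell=\log(1/\rho)$. Let $m$ be a compactly supported probability measure on $\Hn$. If it has a density, also written $m$, put
\[
h(m)=\int\log\big((2\pi e\rho^2)^{n/2}m\big)\,dm .
\]
Otherwise put $h(m)=+\infty$. Let $B\ge0$ be a continuous symmetric $2$-tensor on $\Hn$ with $|B|_\infty:=\sup|B|\le1/C_0$. For a smooth convex function $u$ set
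\[
\mathcal L(u)=\int\Big[\log\det\big(\rho\nabla^2u+\rho^2B+\rho^3I\big)+\frac{n-|\nabla u|^2}2\Big]dm .
\]

\begin{proposition}\label{P-test}
Let $\rho<\rho_0(n)$, let $h_0\le h(m)$ be a real number, and let $D_0$ be a ball containing $\supp m$. There is a smooth convex function $u$ near $D_0$ with $|\nabla u|\le2\ell$ and
\begin{equation}\label{E-noloss}
\mathcal L(u)\ge h_0-\rho^3 .
\end{equation}
Suppose in addition that $|h_0|\le L$, that $h(m)<\infty$, that $\int\min\{\log(\rho^nm),0\}^2dm\le L$, and that some ball $B(y_0,\rho^{2/3})$ has mass at least $1-\rho^{1/4}$. Then we can require
\begin{equation}\label{E-gain}
\mathcal L(u)\ge h_0+\rho^2\Big(\tbinom n2-(n-1)h_0+\int\tr B\,dm-C_0|B|_\infty^2-o(1)\Big),
\end{equation}
where $o(1)$ depends only on $n,L,\rho$ and tends to $0$ with $\rho$.
\end{proposition}

\begin{proof}
Call an error negligible if it can be made arbitrarily small while $\rho$ stays fixed. We omit such errors from the formulas.

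\textbf{Step 1}, reduction to smooth $m$. Let $\bar m$ be a mollification of $m$. Given $u$, let $\bar u,\bar B$ be the corresponding averages of the pull-backs of $u,B$. By concavity, the $m$-integral of $\log\det(\rho\nabla^2\bar u+\rho^2\bar B)-|\nabla\bar u|^2/2$ is at least the $\bar m$-integral of $\log\det(\rho\nabla^2u+\rho^2B)-|\nabla u|^2/2$. For a fine mollification $\bar B\le B+\rho I$ on $D_0$. Also $h(\bar m)\to h(m)$, by Jensen's inequality and lower semicontinuity, and $\bar m\to m$ in $L^1$ if $m$ has a density. So we may assume that $m$ is smooth, provided we make no use of the term $\rho^3I$ and double the radius $\rho^{2/3}$.

\textbf{Step 2}, a Monge-Amp\`ere equation. Choose a ball $B(o,a)$ containing the $1$-neighborhood of $D_0$, and let $D$ be the closed ball of radius $3a$ about $o$. For $\gamma\in L^1(B(o,a))$ with $0\le\gamma\le2\ell^2$, let $\gamma_\delta$ be its mollification at scale $\delta$. By Theorem~\ref{T-MA} and scaling, there are a unique $k>0$ and a unique smooth convex $u$ with
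\[
\det\nabla^2u=k(2\pi)^{n/2}(me^{\gamma_\delta}+\delta),\qquad u|_{\partial D}=0,\qquad u(o)=-3a\ell .
\]
Write $S=\nabla^2u$ and $t=|\nabla u|$. Convexity gives $t\ge\ell$ on $\partial D$. It also gives $u\ge-4a\ell$, and hence $t\le2\ell$, on $B(o,a)$. By the comparison principle $u$ depends continuously on $\gamma$. Gradients of uniformly convergent convex functions converge almost everywhere. Thus $\gamma\mapsto t^2/2$ is continuous in $L^1$, with image in a compact set independent of $\delta$. Schauder's theorem gives a fixed point $\gamma=t^2/2$.

By the same compactness, $\gamma_\delta-\gamma\to0$ in $L^1$ as $\delta\to0$. Therefore the densities
\[
m'=k^{-1}(2\pi)^{-n/2}e^{-t^2/2}\det S
\]
are uniformly bounded and converge to $m$ in $L^1(D)$. With $M=(\rho S)^{-1}$ we get
\begin{equation}\label{E-L}
\mathcal L(u)\ge h(m)+\log k+\int\log\big(1+\rho^2\min\{\tr MB,1\}\big)\,dm' .
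\end{equation}

\textbf{Step 3}, proof of \eqref{E-noloss}. Let $\mathcal G$ be the standard Gaussian measure on $\R^n$, and let $\phi\ge0$ be bounded and non-increasing. Write $\phi(t)e^{-t^2/2}$ as a superposition of indicators of the sets $\{t<s\}$. Lemma~\ref{L-mass} yields
\begin{equation}\label{E-dom}
k\int\phi(t)\,dm'\ge\int_{|v|<\ell}\phi(|v|)\,d\mathcal G(v).
\end{equation}
For $\phi=1$ we obtain $k\ge1-\rho^4$, which proves \eqref{E-noloss}.

For \eqref{E-gain} we may assume $k\le1+\rho$ and $h(m)\le h_0+\rho$, since otherwise \eqref{E-L} gives more. Then \eqref{E-dom} shows, for each fixed $s$, that
\begin{equation}\label{E-tail}
m'\{t>s\}\le\mathcal G\{|v|>s\}+o(1),\qquad\int\min\{t,s\}^2dm'\le n+o(1).
\end{equation}

\textbf{Step 4}, localization. Fix $s_0$. We claim that $\{t<s_0\}\subset B(y_0,\rho^{3/5})$ for small $\rho$. Suppose that $t(y_1)<s_0$ at a point $y_1$ outside this ball. Put $r=2\rho^{2/3}$ and $X=B(y_0,r)\cap\{t\le s\}$, where $s$ is large and fixed. At every point of $X$ the derivative of $u$ towards $y_1$ is at most $s_0$.

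Use normal coordinates at $y_0$, in which the Christoffel symbols on $B(y_0,r)$ are $O(r)$. For $y,y'\in X$, convexity along the geodesic joining them gives
\[
(du(y')-du(y))\cdot(y'-y)\ge-Csr|y'-y|^2 .
\]
So $y\mapsto du(y)+2Csry$ is injective on $X$, with Jacobian at least $(1-o(1))\det S$. Its image lies in a half-space $\{v\cdot v_0\le s_0+o(1)\}$ with $|v_0|=1$. Thus $m'(X)\le\mathcal G\{v\cdot v_0\le s_0\}+o(1)$. But $m'(X)\ge\mathcal G\{|v|\le s\}-o(1)$ by \eqref{E-tail}. For large $s$ this is a contradiction.

\textbf{Step 5}, proof of \eqref{E-gain}. Integrate Lemma~\ref{L-mass} against $se^{-s^2/2}ds$ over $(0,\ell)$, using its second part for $s\le s_0$. Since $(\rho^{3/5})^4=o(\rho^2)$ and $\sigma_{n-2}(S)=\rho^2\sigma_2(M)\det S$, we find
\[
k\ge1-o(\rho^2)+k\rho^2\int\varpi(t)\,\sigma_2(M)\,dm',
\]
where $\varpi(t)=\frac12\int_0^{s_0}se^{(t^2-s^2)/2}(s^2-t^2)_+\,ds$. Given $s>1$, choose $s_0$ so large that $\varpi\ge1-1/s$ on $[0,s]$. Since $\log k\ge1-1/k$, inequality \eqref{E-L} and Lemma~\ref{L-alg} give
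\[
\frac{\mathcal L(u)-h_0}{\rho^2}\ge\Big(1-\frac1s\Big)\int_{\{t\le s\}}\Big[\tbinom n2+(n-1)\log\det M+\tr B-C_0|B|_\infty^2\Big]dm'-o(1).
\]
Here $\log\det M=-\log k-\log((2\pi\rho^2)^{n/2}m')-t^2/2$. By the Cauchy-Schwarz inequality,
\[
\int_{\{t>s\}}\log(\rho^nm')\,dm'\ge-\big(L\,m'\{t>s\}\big)^{1/2}.
\]
Together with \eqref{E-tail}, this shows that $\int_{\{t\le s\}}\log\det M\,dm'\ge-h_0-\epsilon(s)-o(1)$, where $\epsilon(s)$ depends only on $n,L,s$ and tends to $0$ as $s\to\infty$. As $s$ is arbitrary, \eqref{E-gain} follows.
\end{proof}

\section{Weak solutions}\label{S-3}
Let $(P,g)$ be a Riemannian polytope and let $f_0:P\to\Hn$ be smooth. A smooth function $\Psi\ge0$ on $P\times\Hn$ is called a \textbf{potential} if it is convex in $y\in\Hn$, if $\Psi(x,f_0(x))\le1$, and if $b=-\nabla_y\Psi$ and $d_xb$ are bounded. We fix a global orthonormal frame on $\Hn$. Fields depending on $y$ are evaluated at $y=\varphi(x)$ under integrals over $P$.

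\subsection{Configuration spaces and degree}
\begin{proposition}\label{P-weak}
Let $\Psi$ be a potential and $\varepsilon\in(0,1)$. There exist a map $\varphi\in W^{1,2n}(P,\Hn)$ equal to $f_0$ on $\partial P$, a function $w\ge|\det d\varphi|$, fields $A,E$ of linear maps $T_xP\to T_{\varphi(x)}\Hn$, and a measure $N$ on $P$ with values in non-negative symmetric matrices, with the following properties:
\begin{itemize}
\item[$\mathbf{(w1)}$] $A$ has operator norm at most $1$, $\int|E|\le C_1\varepsilon^{1/2n}$, and $\int\tr dN+\int(w+w^{1+1/n})\le C_1$.
\item[$\mathbf{(w2)}$] $\int\tr(S\,dN)\ge n\int(\det S)^{1/n}w^{1+1/n}$ for every continuous symmetric $S\ge0$.
\item[$\mathbf{(w3)}$] For every $C^2$ field $Z(x,y)\in T_y\Hn$ which vanishes for $x$ near $\partial P$,
\[
\int\tr(\nabla_yZ\,dN)+\int\ip{wA+E}{d_xZ}=\int w\ip bZ .
\]
\end{itemize}
The constant $C_1$ depends only on $(P,g)$ and on a Lipschitz bound for $f_0$.
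\end{proposition}

\begin{proof}
For an invertible linear map $L$ between Euclidean spaces put $\mathcal A(L)=|\det L|\,L(L^TL)^{-1/2}$. For singular $L$ put $\mathcal A(L)=0$. This map is continuous. Set $p=2n$ and $\mathcal A_\varepsilon(L)=\mathcal A(L)+\varepsilon|L|^{p-2}L$. The matrix $N(L)=L\mathcal A_\varepsilon(L)^T$ is symmetric and non-negative, and
\begin{equation}\label{E-N}
(\det N(L))^{1/n}\ge|\det L|^{1+1/n},\qquad\tr N(L)\ge n|\det L|^{1+1/n}+\varepsilon|L|^p .
\end{equation}

Take shape-regular, quasi-uniform triangulations of $P$ with mesh $h\to0$. Our configuration space $X_h$ consists of the continuous piecewise affine maps $\xi:P\to\R^n$ vanishing on $\partial P$. A configuration gives a map $\varphi_\xi(x)=\exp_{f_0(x)}\xi(x)$, and each $\xi'\in X_h$ gives a variation $V=d\exp_{f_0}(\xi)\,\xi'$ of it. Define a continuous map $\mathcal F:X_h\to X_h^*$ by
\[
\mathcal F(\xi)\xi'=\int\ip{\mathcal A_\varepsilon(d\varphi_\xi)}{\nabla V}-\int|\det d\varphi_\xi|\,\ip bV .
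\]
For $\xi'=\xi$ we have $V=-\log_{\varphi_\xi}f_0$. Convexity gives $\ip bV\le\Psi(x,f_0)-\Psi(x,\varphi_\xi)\le1$. Half the squared distance has Hessian at least $I$, and $\log_y$ is $1$-Lipschitz. By \eqref{E-N} and Young's inequality,
\[
\mathcal F(\xi)\xi\ge\int\tr N(d\varphi_\xi)-C\int\big(|\det d\varphi_\xi|+\varepsilon|d\varphi_\xi|^{p-1}\big)\ge\frac12\int\tr N(d\varphi_\xi)-C .
\]
By Morrey's inequality this is positive on large spheres in $X_h$. So $\mathcal F$ has degree one there, and has a zero $\xi_h$. The corresponding map $\varphi_h$ satisfies $\int\tr N(d\varphi_h)\le2C$.

Let $h\to0$ with $\varepsilon$ fixed. The $\xi_h$ are bounded in $W^{1,p}$. Along a subsequence, $\varphi_h\to\varphi$ uniformly and weakly in $W^{1,p}$. We may also assume that $|\det d\varphi_h|$, $\mathcal A(d\varphi_h)$, $\varepsilon|d\varphi_h|^{p-2}d\varphi_h$ and $N(d\varphi_h)$ converge weakly, the last as measures. Their limits define $w$, $wA$, $E$ and $N$. Theorem~\ref{T-Sob} gives $w\ge|\det d\varphi|$, and H\"older's inequality gives $\mathbf{(w1)}$. Property $\mathbf{(w2)}$ follows from $\tr(SN)\ge n(\det S\det N)^{1/n}$, from \eqref{E-N}, and from the convexity of $w^{1+1/n}$.

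For $\mathbf{(w3)}$, the variation $Z(x,\varphi_h)$ corresponds to $\xi'=\Xi(x,\xi_h(x))$, where $\Xi$ is a fixed $C^2$ map. Let $I_h\xi'\in X_h$ be its nodal interpolant. On each simplex,
\[
|d(\xi'-I_h\xi')|\le Ch(1+|d\xi_h|)^2,\qquad h|d\xi_h|\le Ch^{1/2}\|d\xi_h\|_{L^p}.
\]
Hence $\xi'-I_h\xi'\to0$ in $W^{1,p}$, and we can pass to the limit in $\mathcal F(\xi_h)I_h\xi'=0$.
\end{proof}

\subsection{The main estimate}
\begin{proposition}\label{P-main}
Assume $\mathbf{(c1)}$. Let $V\in C(P)$ and $\delta>0$ satisfy, for all $x$, $y$ and all real $w\ge0$,
\begin{equation}\label{E-V}
\big(\tfrac12|b|^2-\|d_xb\|_1\big)w+n(\det\nabla_y^2\Psi)^{1/n}w^{1+1/n}\ge V(x)w-\delta .
\end{equation}
Let $\beta\in C^3(P,[0,1])$ vanish near $\partial P$, and put $\eta=\beta^2$. Let $\zeta$ be a $C^1$ vector field on $P$, let $a\in C(P)$ and $\theta\in C(P,[0,1])$, and let $B$ be as in Proposition~\ref{P-test}. Then the solutions of Proposition~\ref{P-weak} satisfy
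\[
\begin{aligned}
\limsup_{\varepsilon\to0}\Big\{&\int\big[\eta\big(V-\dv\zeta-\tfrac12|\zeta|^2\big)-2|\nabla\beta|^2\big]w+(n-1)\int\eta\big((1+a)w-e^a\big)\\
&+\int\eta\theta\,w\tr B-\int\eta\theta\tr(B\,dN)\Big\}\le\delta\Vol(P)+C_0C_1|B|_\infty^2 .
\end{aligned}
\]
\end{proposition}

\begin{proof}
We fix a large number $L$, then a small scale $\rho$, and then let $\varepsilon\to0$. All test fields below, and their derivatives along $P$, are bounded independently of $\varepsilon$. So the terms containing $E$ tend to $0$, and we omit them. The symbol $o(1)$ refers to $\rho\to0$ and is uniform in $\varepsilon$.

For $x\in\supp\beta$ and $z=\exp_x(\rho v)$, put $\chi(z)=(2\pi\rho^2)^{-n/2}e^{-|v|^2/2}$, multiplied by the square of a cut-off function at a fixed small distance from $x$. The cut-off changes the integrals below by $O(\rho^j)$ for every $j$, and we omit these errors too. Write
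\[
W(x)=\int\chi w,\qquad\mathcal I(x)=\rho^{-2}\int\chi w\Big(n-|v|^2+\log\frac wW\Big),\qquad B_x=\theta(x)B .
\]

\textbf{Step 1}, a local inequality. Let $Z(y)$ be a vector field on $\Hn$, and apply $\mathbf{(w3)}$ to $\chi(Z-b)$. For $\alpha=-A\nabla\log\chi$ we have
\[
\ip{\alpha+b}{Z-b}=\tfrac12\big(|\alpha|^2+|Z|^2-|b|^2-|\alpha+b-Z|^2\big),\qquad|\alpha|\le|v|/\rho .
\]
Also $\ip A{d_xb}\le\|d_xb\|_1$. With $\mathbf{(w2)}$ and \eqref{E-V} this gives
\begin{equation}\label{E-loc1}
\int\chi\tr(\nabla Z\,dN)+\int\chi(Vw-\delta)\le\frac12\int\chi w\big(|Z|^2+\rho^{-2}|v|^2\big).
\end{equation}

Suppose $W>0$, and let $m$ be the image of $\chi w\,dz/W$ under $\varphi$. If $m$ has a density, then
\begin{equation}\label{E-dens}
m(\varphi(z))\ge\chi(z)/W\qquad\text{for $\chi w\,dz$-almost every }z.
\end{equation}
Indeed, if this failed on a set $X$ of positive measure, Theorem~\ref{T-Sob} would give
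\[
m(\varphi(X))\le\int_Xm(\varphi)\,w<\int_X\chi w/W\le m(\varphi(X)).
\]
In all cases, therefore, $h(m)\ge h_0$, where
\[
Wh_0=\frac12\int\chi w(n-|v|^2)-W\log W .
\]
Take $Z=\nabla u/\rho$, with $u$ convex on a ball containing $\varphi(P)$. Property $\mathbf{(w2)}$ and the inequality $ns^{1/n}\ge n+\log s$ give
\[
\int\chi\tr\big((\nabla Z+B_x+\rho I)\,dN\big)\ge\rho^{-2}\int\chi w\big[n+\log w+\log\det(\rho\nabla^2u+\rho^2B_x+\rho^3I)\big].
\]
Inserting this into \eqref{E-loc1}, we obtain
\begin{equation}\label{E-loc2}
\mathcal I(x)+\rho^{-2}W\big(\mathcal L(u)-h_0\big)+\int\chi(Vw-\delta)\le\int\chi\tr\big((B_x+\rho I)\,dN\big).
\end{equation}
If $W=0$, this holds trivially with the first two terms equal to $0$.

\textbf{Step 2}, the gain from curvature. By \eqref{E-noloss}, the second term of \eqref{E-loc2} can always be replaced by $-\rho W$. Put $W_4=\int\chi w(1+|v|^4)$. Call $x$ \textbf{good} if $W\ge1/L$, $W_4\le L$ and $\int\chi\tr dN\le L$. We claim that for good $x$ the second term can be replaced by $G(x)-o(1)$, where
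\[
G(x)=\Big(\tbinom n2-C_0|B|_\infty^2\Big)W-(n-1)Wh_0+\int\chi w\tr B_x .
\]
If $h(m)=\infty$, apply \eqref{E-noloss} with $h_0+1$. Suppose that $h(m)<\infty$ and that some ball of radius $r=\rho^{2/3}$ has mass at least $1-\rho^{1/4}$. By \eqref{E-dens}, the other hypotheses of \eqref{E-gain} hold with a constant depending on $L$, and the claim follows.

In the remaining case, take a partition of unity $\{\pi_j\}$ on $\Hn$ with supports of diameter less than $r$ and $\sum|\nabla\pi_j|\le C/r$. Put $m_j=\int\pi_j\,dm$. For $m_j>0$ let $u_j$ be given by \eqref{E-noloss} for the measure $\pi_jm/m_j$, and otherwise let $u_j=0$. For each $y$, the indices with $\pi_j(y)>0$ satisfy $\sum m_j\le1-\rho^{1/4}$. By Jensen's inequality,
\[
\sum m_j\,h(\pi_jm/m_j)=h(m)+\int\sum\pi_j\log\frac{\pi_j}{m_j}\,dm\ge h_0+\rho^{1/4}.
\]
Repeat Step 1 with $Z=\sum\pi_j\nabla u_j/\rho$, noting that $|Z|^2\le\sum\pi_j|\nabla u_j|^2/\rho^2$. The derivatives of the $\pi_j$ cost at most $C\ell L/(\rho r)$. So the second term of \eqref{E-loc2} is replaced by a quantity which is at least
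\[
\rho^{-2}\big((\rho^{1/4}-\rho^3)/L-C\ell L\rho^{1/3}\big).
\]
This tends to infinity, which proves the claim.

The functions $W$ and $W_4$ are bounded in $L^{1+1/n}$. The set where $W_4>L$ or $\int\chi\tr dN>L$ has measure $O(1/L)$. Moreover $|G|\le C(\sqrt{WW_4}+|W\log W|)$. Hence the integral of $|G|$ over the points which are not good tends to $0$ as $L\to\infty$, uniformly in $\rho$ and $\varepsilon$.

\textbf{Step 3}, integration over $x$. Multiply \eqref{E-loc2} by $\eta(x)$ and integrate. Since $W\log W\ge(1+a)W-e^a$ and $\int(n-|v|^2)\,d\mathcal G=0$,
\[
\int\eta G\ge\Big(\tbinom n2-C_0|B|_\infty^2\Big)\int\eta w+(n-1)\int\eta\big((1+a)w-e^a\big)+\int\eta\theta\,w\tr B-o(1).
\]
It remains to estimate $\int\eta\mathcal I$. For a $C^1$ vector field $Y$, Jensen's inequality gives
\[
\int\chi w\log\frac wW\ge\int\chi w\,\rho\ip{Y(x)}v-W\log\int\chi e^{\rho\ip{Y(x)}v}.
\]
The volume density in normal coordinates is $1-\rho^2\mathrm{Ric}(v,v)/6+O(\rho^3|v|^3)$. So the last logarithm equals $\rho^2(|Y|^2/2-\Sc/6)+o(\rho^2)$. Now integrate first in $x$, in normal coordinates centered at $z$, and use $\int(n-|v|^2)v_iv_j\,d\mathcal G=-2\delta_{ij}$. The term $n-|v|^2$ contributes $-\Delta\eta+\eta\Sc/3$, and the term $\rho\ip Yv$ contributes $-\dv(\eta Y)$. Thus
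\[
\int\eta\mathcal I\ge\int\big[\tfrac12\eta\Sc-\Delta\eta-\dv(\eta Y)-\tfrac12\eta|Y|^2\big]w-o(1).
\]
For $Y=\zeta-\nabla\eta/(\eta+s)$ with $s>0$, the bracket is at least
\[
\eta\big(\tfrac12\Sc-\dv\zeta-\tfrac12|\zeta|^2\big)-2|\nabla\beta|^2-\frac s{\eta+s}\big(\Delta\eta+\ip\zeta{\nabla\eta}\big).
\]
The last term tends to $0$ uniformly with $s$, because $\nabla\eta$ and $\Delta\eta$ vanish where $\eta$ does. Since $\frac12\Sc+\binom n2\ge0$, the proposition follows.
\end{proof}

\section{Volume comparison}\label{S-4}
Let $P$ and $Q$ be as in Theorem~\ref{T-B}. Denote the facets of $P$ by $F_i$, and the face of $Q$ corresponding to a face $F$ by $F'$. Near $F_i$, let $s_i$ be the inward signed $g$-distance to the hyperplane of $F_i$, and put $\nu_i=-\nabla s_i$. Condition $\mathbf{(c2)}$ says that $\dv\nu_i\ge0$ on $F_i$. In the hyperboloid model $\Hn\subset\R^{n,1}$, write $Q=\{y:\ip y{q_i}\le0\text{ for all }i\}$ with unit spacelike vectors $q_i$. For $y\in Q$, the normal cone $\mathcal C(y)$ is generated by those $q_i$ with $y\in F_i'$. Let $Q_\delta$ be the set of points of $Q$ at distance more than $\delta$ from $\partial Q$.

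Fix $\kappa>0$. We need a smooth map $f:P\to Q$ which sends a neighborhood of each face $F$ into $F'$, and such that
\begin{equation}\label{E-f}
f(x)\in F_i'\quad\Longrightarrow\quad d(x,F_i)<\kappa .
\end{equation}
For each face $F$, including $P$, remove from the $\kappa$-neighborhood of $F$ all faces not containing $F$. These open sets cover $P$. Take a subordinate partition of unity $\{\pi_F\}$ and relative interior points $y_F\in F'$, and put $f=\sum\pi_Fy_F$ in the Klein model. Since $f$ preserves faces, $f:\partial P\to\partial Q$ has degree $\pm1$.

\subsection{The collar}
Condition $\mathbf{(c3)}$ says nothing about facets which meet in codimension at least three. We first remove this difficulty at a small cost.

\begin{lemma}\label{L-q}
For every $\delta>0$ there are a smooth vector field $\zeta_0$ on $P$ and smooth unit vectors $\tilde q_i(x)\in\mathcal C(f(x))$, defined for $x$ near $F_i$, such that
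\begin{itemize}
\item[$(i)$] $\ip{\tilde q_i}{\tilde q_j}>\ip{\nu_i}{\nu_j}$ on $F_i\cap F_j$ for $i\ne j$;
\item[$(ii)$] $\ip{\zeta_0}{\nu_i}>2\|d\tilde q_i\|_1$ on $F_i$;
\item[$(iii)$] $\dv\zeta_0+|\zeta_0|^2\le\delta$ on $P$.
\end{itemize}
Moreover, $\tilde q_i$ and the image of $d\tilde q_i$ are orthogonal to $f$ and to the image of $df$.
\end{lemma}

\begin{proof}
For a proper face $F$, let $p_F$ be the point of least norm in the convex hull of $\{q_i:F_i\supset F\}$. Then $\ip{p_F}{q_i}>0$ for these $i$. Choose a neighborhood of the relative interior of $F$ which $f$ maps into $F'$ and which meets only facets containing $F$. Combining the $p_F$ by a subordinate partition of unity, we obtain $p(x)\in\mathcal C(f(x))$ near $\partial P$, with $\ip p{q_i}>0$ on $F_i$.

Let $\tau:P\to(0,1]$ be smooth and equal to $1$ on all faces of codimension three. Let $\tilde q_i$ be the normalization of $(1-\tau)q_i+\tau p$. Each constant vector occurring in $\tilde q_i$ is orthogonal to $f$ near the support of its coefficient. This gives the last assertion. For $s>0$, the map $q\mapsto(q+sp)/|q+sp|$ strictly decreases lengths on the hemisphere $\ip qp>0$. So $(i)$ follows from $\mathbf{(c3)}$ for adjacent facets. For the other pairs, $\tilde q_i=\tilde q_j$ on $F_i\cap F_j$. Also
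\begin{equation}\label{E-dq}
\|d\tilde q_i\|_1\le C(\tau+|\nabla\tau|)\quad\text{on }F_i,
\end{equation}
with $C$ independent of $\tau$. It remains to choose $\tau$ and $\zeta_0$.

Fix a smooth field $X$ on $P$ with $\ip X{\nu_i}\ge1$ on each $F_i$, for example a radial one. Let $F$ be a face of codimension three. Let $r$ be positive off $F$ and equal near $F$ to the $g$-distance from the affine span of $F$, with $r^2$ smooth. Put $X_F(x)=\Pi(x)-x_F$, where $\Pi$ is an affine projection onto that span and $x_F$ is a relative interior point of $F$. Then $\Delta r^2=6+O(r)$ and $X_F(r)=O(r)$. If $F_i\supset F$, then $\ip{X_F}{\nu_i}=0$ and $\ip{\nabla r}{\nu_i}=O(r)$ on $F_i$. If $F_i\not\supset F$, then $\ip{X_F}{\nu_i}>0$ on $F_i\cap F$. Set
\[
r_F=\sqrt{r^2+r_0^2},\qquad\zeta_F=(-\nabla r_F+KX_F+cX)/r_F .
\]
Note that $-\Delta\log r_F\le-r_F^{-2}+O(r_F^{-1})$. For $K$ large and $c>0$ small we get, uniformly in $r_0\in(0,1)$,
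\[
\dv\zeta_F\le-\frac1{2r_F^2}+C,\qquad|\zeta_F|\le\frac C{r_F},\qquad\ip{\zeta_F}{\nu_i}\ge\frac c{r_F}-C\ \text{ on }F_i .
\]
Put $\zeta_0=\alpha(\sum_F\zeta_F+C'X)$, with $C'$ large and then $\alpha>0$ small. Then $(iii)$ holds for all $r_0$, and $\ip{\zeta_0}{\nu_i}\ge\alpha(1+c\sum_Fr_F^{-1})$ on $F_i$.

Let $\tau_F\in[0,1]$ be a logarithmic cut-off function of $r_F$, equal to $1$ for $r_F\le2r_0$ and to $0$ for $r_F\ge\sqrt{r_0}$. Then $r_F(\tau_F+|\nabla\tau_F|)\to0$ uniformly as $r_0\to0$. By \eqref{E-dq}, the function $\tau=1-(1-r_0)\prod_F(1-\tau_F)$ gives $(ii)$ for small $r_0$.
\end{proof}

\begin{lemma}\label{L-U}
For every small $\delta>0$ there are a $C^2$ map $U:P\to\R^{n,1}$, a $C^1$ vector field $\zeta$, a function $\beta\in C^3(P,[0,1])$ and continuous functions $c_i,H\ge0$ with the following properties:
\begin{itemize}
\item[$\mathbf{(u1)}$] $U(x)\in\mathcal C(f(x))$, and the image of $dU$ is orthogonal to $f$ and to the image of $df$.
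\item[$\mathbf{(u2)}$] $\beta=0$ near $\partial P$ and $\beta=1$ outside the $\delta$-neighborhood of $\partial P$. Each $c_i$ vanishes outside the $\delta$-neighborhood of $F_i$.
\item[$\mathbf{(u3)}$] $|U|\le\sum c_i+H$ and $|\nabla\beta|\le\beta H+\delta$.
\item[$\mathbf{(u4)}$] For every $C^1$ vector field $\xi$ on $P$,
\[
\begin{aligned}
&\beta^2\big(\tfrac12|U|^2-\|dU\|_1-\dv(\zeta+\xi)-\tfrac12|\zeta+\xi|^2\big)-2|\nabla\beta|^2\\
&\qquad\ge\beta^2\big(\tfrac14H^2+\textstyle\sum c_i\ip\xi{\nu_i}-\dv\xi-|\xi|^2\big)-2\delta .
\end{aligned}
\]
\end{itemize}
\end{lemma}

\begin{proof}
Take $\zeta_0,\tilde q_i$ from Lemma~\ref{L-q}. Let $\lambda$ be large and $K=30\log\lambda$. Put
\[
\psi=K\sum(1-\lambda s_i)_+^4,\qquad c_i=4K\lambda(1-\lambda s_i)_+^3,\qquad U_0=\sum c_i\tilde q_i .
\]
Then $\nabla\psi=\sum c_i\nu_i$ and $\Delta\psi=\sum(|\nabla c_i|+c_i\dv\nu_i)$. For large $\lambda$ the strict inequalities of Lemma~\ref{L-q} persist on the supports of the $c_i$. Using also $\mathbf{(c2)}$ and the field $X$, we find $\alpha>0$, independent of $\lambda$, such that
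\[
\sum c_i\ge|U_0|\ge|\nabla\psi|\ge\alpha\sum c_i,\qquad\ip{\zeta_0}{\nu_i}+\dv\nu_i-2\|d\tilde q_i\|_1\ge\alpha\ \text{ on }\supp c_i .
\]
Comparing all terms with the largest of the numbers $(1-\lambda s_i)_+$ shows that $\psi\sum|\nabla c_i|\le C(\sum c_i)^2$. Hence $\sum|\nabla c_i|\le|U_0|^2/4$ wherever $\psi\ge\psi_0$, with $\psi_0$ independent of $\lambda$.

Choose smooth monotone functions $\gamma,\beta$ of $\psi$ with values in $[0,1]$. The function $\gamma$ rises from $0$ to $1$ on $[\psi_0,K/3]$, and $\beta$ falls from $1$ to $0$ on $[K/3,2K/3]$. As $K/3=10\log\lambda$, we can require
\[
\gamma'\le\gamma/4+\lambda^{-2},\qquad|\beta'|\le\beta/4+\lambda^{-2}.
\]
Set $U=(1+\gamma)U_0$, $\zeta=\zeta_0-\nabla\psi$ and $H=\sqrt\gamma\,|U_0|$. Since $\psi\ge K$ on $\partial P$ and $\lambda^{-2}\sum c_i\to0$ uniformly, properties $\mathbf{(u1)}$--$\mathbf{(u3)}$ hold for large $\lambda$, and $2|\nabla\beta|^2\le\beta^2H^2/4+\delta$. Furthermore,
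\[
\|dU\|_1\le(1+\gamma)\sum\big(|\nabla c_i|+c_i\|d\tilde q_i\|_1\big)+\gamma'|U_0|^2 .
\]
It follows that
\[
\begin{aligned}
&\tfrac12|U|^2-\|dU\|_1+\Delta\psi-\tfrac12|\nabla\psi|^2+\ip{\zeta_0}{\nabla\psi}\\
&\qquad\ge\gamma|U_0|^2-\gamma\sum|\nabla c_i|-\gamma'|U_0|^2+\alpha\sum c_i\ \ge\ \tfrac12H^2 .
\end{aligned}
\]
Together with $\dv\zeta_0+\frac12|\zeta_0+\xi|^2\le\delta+|\xi|^2$, this gives $\mathbf{(u4)}$.
\end{proof}

\subsection{The potential}
We must turn the normal vector $U(x)$ into a force defined at every point of $Q$, without decreasing its length or increasing its derivative in $x$.

\begin{lemma}\label{L-Y}
The hypersurface $\mathcal Y=\{y+U:y\in Q,\ U\in\mathcal C(y)\}\subset\R^{n,1}$, with its induced length metric, is a CAT(0) space containing $Q$ isometrically as a convex subset. The distance from $y+U$ to $Q$ equals $|U|$ and is attained at $y$.
\end{lemma}

\begin{proof}
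The function $\ip z\cdot$ has maximum $-1$ on $Q$, attained at $y$, exactly when $z\in y+\mathcal C(y)$. In that case $y$ is the only maximum point. Thus $\mathcal Y$ is the graph of the convex function
\[
z_0=\max_{y\in Q}\,(1+z_1y_1+\dots+z_ny_n)/y_0 .
\]
This function is $C^1$, and its slope is bounded by a constant less than $1$. Its Euclidean mollifications have complete, simply connected, spacelike graphs, of non-positive curvature by the Gauss equation. Their metrics converge locally uniformly to that of $\mathcal Y$, so $\mathcal Y$ is CAT(0).

Over each face of $Q$, the metric is the product of the metrics of the face and of its normal cone. So the maps $y+U\mapsto y$ and $y+U\mapsto|U|$ are $1$-Lipschitz, which gives the other assertions.
\end{proof}

\begin{lemma}\label{L-pot}
Given $\delta$ and $U$ as in Lemma~\ref{L-U}, there are a smooth map $f_0$ within distance $\delta$ of $f$, with Lipschitz bound depending only on $f$, and a potential $\Psi$ satisfying \eqref{E-V} with $V=\frac12|U|^2-\|dU\|_1-\delta$. Moreover, there is a continuous field $b_1(x,y)$, equal to $b$ for $y\in Q_\delta$, such that
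\begin{equation}\label{E-b1}
|b_1|\le|U|+\delta,\qquad\ip{b_1}{\log_yf(x)}\ge-\delta,\qquad\ip{b-\mathbf 1_Q(y)b_1}{\log_yy'}\ge0
\end{equation}
for all $x\in P$, $y\in\Hn$ and $y'\in Q_\delta$.
\end{lemma}

\begin{proof}
For large $s$, put $z(x)=f(x)+sU(x)\in\mathcal Y$ and
\[
\Psi_0(x,y)=\frac{d_{\mathcal Y}(y,z(x))^2-s^2|U(x)|^2}{2s},\qquad y\in Q .
\]
By Lemma~\ref{L-Y} and Theorem~\ref{T-CAT}, this function is convex in $y$, non-negative, and zero at $y=f(x)$. For interior points $y$, the field $b_0=-\nabla_y\Psi_0=s^{-1}\log_yz(x)$ is continuous, and
\[
|U|\le|b_0|\le|U|+\operatorname{diam}(Q)/s .
\]
By $\mathbf{(u1)}$, the metric induced by $z$ is $|df|^2+s^2|dU|^2$. Since $\log_y$ is $1$-Lipschitz on $\mathcal Y$,
\[
\|d_xb_0\|_1\le\|dU\|_1+\|df\|_1/s .
\]
Extend $\Psi_0(x,\cdot)$ to a convex function on $\Hn$ by the formula
\[
\min_{y'\in Q}\big[\Psi_0(x,y')+(|U(x)|+\operatorname{diam}(Q)/s)\,d(y,y')\big].
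\]

Let $f_0$ be $f$ followed by a Klein homothety into the interior of $Q$, so close to the identity that $d(f,f_0)\le\delta$ and $\Psi_0(x,f_0(x))\le1/2$. Choose a smooth function $\vartheta$ on $\Hn$ with bounded gradient and $\nabla^2\vartheta>0$. We require that $\vartheta<0$ on $Q_\delta\cup f_0(P)$ and that $K=\{\vartheta\le\vartheta_0\}$ lies in the interior of $Q$, for some $\vartheta_0>0$. To obtain it, mollify the distance to the convex hull of $Q_\delta\cup f_0(P)$, add a small multiple of $\sqrt{1+d(o,\cdot)^2}$ for a fixed point $o$, and subtract a small constant.

Mollify $\Psi_0$ in both variables, composing in $x$ with a homothety into $P$. This gives a smooth function $\Psi_1\ge0$, convex in $y$, such that $b_1=-\nabla_y\Psi_1$ and $d_xb_1$ are bounded. For $s$ large and a fine mollification, we have $\Psi_1(x,f_0(x))\le1$, $\Psi_1(x,f(x))\le\delta$, $|b_1|\le|U|+\delta$, and
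\begin{equation}\label{E-K}
\tfrac12|b_1|^2-\|d_xb_1\|_1\ge V+\delta/2\qquad\text{for }y\in K .
\end{equation}
Convexity gives the second inequality of \eqref{E-b1}.

Let $\Theta(t)=0$ for $t\le0$ and $\Theta'(t)=e^{-1/t}$ for $t>0$. Put $\Psi=\Psi_1+\Lambda\Theta(\vartheta)$ with $\Lambda$ large. This is a potential. With $k=\Lambda\Theta'(\vartheta)$ we have $b=b_1-k\nabla\vartheta$ and $d_xb=d_xb_1$. Where $k>0$,
\[
\nabla_y^2\Psi\ge k\big(\nabla^2\vartheta+\vartheta^{-2}d\vartheta\otimes d\vartheta\big),
\]
and $|\nabla\vartheta|$ is bounded below. Fix $k_0>0$ small and $k_1$ large, independently of $\Lambda$. We verify \eqref{E-V} in three cases:
\begin{itemize}
\item[$(i)$] If $k\le k_0$, then $y\in K$ for large $\Lambda$, and \eqref{E-K} applies.
\item[$(ii)$] If $k\ge k_1$, then $\frac12|b|^2\ge V+\|d_xb\|_1$.
\item[$(iii)$] If $k_0\le k\le k_1$, then $\vartheta\to0$ and $\det\nabla_y^2\Psi\to\infty$ uniformly as $\Lambda\to\infty$. Young's inequality then gives \eqref{E-V}.
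\end{itemize}
The last inequality of \eqref{E-b1} holds for $y\in Q$ by convexity of $\vartheta$. It holds for $y\notin Q$ by convexity of $\Psi$, because $\Psi(x,y)\ge\Psi(x,y')$ when $\Lambda$ is large.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{T-B}}]
Apply Proposition~\ref{P-weak} to the potential of Lemma~\ref{L-pot}. Then apply Proposition~\ref{P-main} with the function $\beta$ and the field $\zeta+\xi$ of Lemma~\ref{L-U}. We obtain
\begin{equation}\label{E-final}
\begin{aligned}
\limsup_{\varepsilon\to0}\Big\{&\int\eta w\Big(\tfrac14H^2+\sum c_i\ip\xi{\nu_i}-\dv\xi-|\xi|^2\Big)+(n-1)\int\eta\big((1+a)w-e^a\big)\\
&+\int\eta\theta\,w\tr B-\int\eta\theta\tr(B\,dN)\Big\}\le C\big(\delta+|B|_\infty^2\big),
\end{aligned}
\end{equation}
where $C$, like $C_1$, is independent of $\delta$.

On $\partial P$ the map $\varphi$ is within distance $\delta$ of $f$. So it has degree $\pm1$ over $Q_\delta$, and its image contains $Q_\delta$. By Theorem~\ref{T-Sob}, the measure $\varphi_*(w\,dx)$ dominates the volume measure of $Q_\delta$. By $\mathbf{(w1)}$, $\mathbf{(u2)}$ and H\"older's inequality, $\int(1-\eta)w\le C\delta^{1/(n+1)}$. Hence
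\begin{equation}\label{E-cover}
\int\eta w\ge\Vol(Q_\delta)-C\delta^{1/(n+1)} .
\end{equation}
Taking $\xi$, $a$ and $B$ equal to zero in \eqref{E-final} gives $\limsup\int\eta w\le\Vol(P)+C\delta$. Let $\delta\to0$.
\end{proof}

\section{Rigidity}\label{S-5}
\begin{proposition}\label{P-eq}
In Theorem~\ref{T-B}, suppose that $\Vol(P)=\Vol(Q)$ and $\Area(\partial P)\le\Area(\partial Q)$. Then the two areas are equal, and $d_P(v_1,v_2)\le d_Q(v_1',v_2')$ for all vertices $v_1,v_2$ of $P$.
\end{proposition}

\begin{proof}
Keep $\kappa$ and $f$ fixed, and let $\delta\to0$ along a sequence. By a diagonal argument, choose $\varepsilon=\varepsilon(\delta)$ so that the expression in \eqref{E-final} is at most $C|B|_\infty^2+o(1)$ for every $(\xi,a,\theta,B)$ in a prescribed countable family. Countably many choices suffice below. We also arrange that $\int|E|(1+|\nabla\eta|)\to0$.

\textbf{Step 1}, limit measures. By \eqref{E-cover}, $\int\eta(w-1)\ge-o(1)$. So we can vary $\xi$, $a$ and $B$ one at a time.

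With all three equal to zero, we get $\int\eta w\to\Vol(P)$ and $\int\eta wH^2\to0$. By $\mathbf{(u3)}$, $\int w|\nabla\eta|\to0$. Replacing $a$ by $sa$ and letting $s\to0$ shows that $\eta w\,dx\to dx$ weakly.

Next let $\xi$ satisfy $\ip\xi{\nu_i}\ge1$ on each $F_i$. Replacing $\xi$ by $s\xi$ and letting $s\to0^+$ gives
\[
\limsup\int\eta w\sum c_i\le\int_P\dv\xi=\sum\int_{F_i}\ip\xi{\nu_i}.
\]
The infimum of the right side over such $\xi$ is $\Area(\partial P)$. By $\mathbf{(u3)}$ and \eqref{E-b1}, $\limsup\int\eta w|b_1|\le\Area(\partial P)$.

Push the measures $\eta w\,dx$, $\eta N$ and $\eta w\,\mathbf 1_Qb_1\,dx$ forward to $P\times\Hn$ by $x\mapsto(x,\varphi(x))$. Let $\mu$, $\mathcal N$ and $R$ be their vague limits along a subsequence. The second marginal of $\mu$ dominates the volume measure of $Q$, and the total masses tend to $\Vol(Q)$. So this marginal is exactly the volume measure of $Q$. Replacing $B$ by $sB$ in \eqref{E-final} and letting $s\to0^+$ gives the first of the relations
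\begin{equation}\label{E-lim}
\mathcal N\ge I\mu,\qquad|R|(P\times Q)\le\Area(\partial P),\qquad\ip{\log_yf(x)}{R}\ge0 .
\end{equation}
The last one is an inequality of measures, which comes from \eqref{E-b1}.

\textbf{Step 2}, the limit equation. Call a $C^2$ field $Z$ on $\Hn$ \textbf{outward} if there is a compact set $K$ in the interior of $Q$ with this property: for each $y\notin K$, the vector $-Z(y)$ is a non-negative multiple of $\log_yy'$ for some $y'\in K$. By Lemma~\ref{L-pot}, an outward field satisfies $\ip bZ\le\mathbf 1_Q\ip{b_1}Z$ for small $\delta$. We apply $\mathbf{(w3)}$ to $\eta(x)\chi(x)Z(y)$, where $\chi\ge0$ is smooth and $Z$ is bounded. The terms containing $E$ or $\nabla\eta$ tend to $0$.

First take $\chi=1$ and $Z=\nabla\phi(d(\cdot,K))$, where $K$ is a smooth convex body in the interior of $Q$. Here $\phi$ is smooth with bounded derivative, vanishes up to $\max_Qd(\cdot,K)$, and has $\phi''>0$ beyond that value. Then $\nabla Z\ge0$, and $\nabla Z>0$ wherever $Z\ne0$. Also $\ip bZ\le0$. So $\mathcal N$ vanishes where $Z\neq0$. Letting $K$ exhaust the interior of $Q$, we see that $\mathcal N$ is supported in $P\times Q$.

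For outward $Z$ with compact support we get in the limit
\begin{equation}\label{E-out}
\int\chi\tr(\nabla Z\,d\mathcal N)\le\int|\nabla\chi||Z|\,d\mu+\int\chi\ip Z{dR}.
\end{equation}

\textbf{Step 3}, the boundary. Let $T\chi$ be the density on $Q$ of the second marginal of $\chi\mu$. The operator $T$ is linear and positive, and $T1=1$.

Let $r$ be the inward signed distance to the hyperplane of $F_i'$, and put $\nu=-\nabla r$. Let $\phi$ be smooth and supported in a small ball about a relative interior point of $F_i'$. The field $Z=\phi^2(1-r/s)_+^3\,\nu$ is outward. On $Q$ we have
\[
\nabla Z=\tfrac3s\phi^2(1-r/s)_+^2\,\nu\otimes\nu+2\phi(1-r/s)_+^3\,\nu\otimes\nabla\phi+O(s).
\]
As a quadratic form, this is at least $(1-\sqrt s)$ times its first term, minus $O(\sqrt s)$. Use $\mathcal N\ge I\mu$ in \eqref{E-out} and let $s\to0$. Whenever $T\chi$ is continuous on $Q$, we obtain
\begin{equation}\label{E-face}
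\int_{F_i'}\phi^2\,T\chi\le\int_{P\times F_i'}\chi\phi^2\ip{q_i}{dR}.
\end{equation}

Take $\chi=1$. Then \eqref{E-face} and \eqref{E-lim} give
\[
\Area(\partial Q)\le|R|(P\times Q)\le\Area(\partial P),
\]
so equality holds throughout. It follows that the second marginal of $|R|$ is the area measure of $\partial Q$, and that $R=q_i|R|$ over $F_i'$. For $y\in F_i'$, the inequality $\ip{\log_yf(x)}{q_i}\ge0$ forces $f(x)\in F_i'$. By \eqref{E-lim} and \eqref{E-f},
\begin{equation}\label{E-label}
d(x,F_i)<\kappa\qquad\text{for $|R|$-almost every }(x,y)\in P\times F_i' .
\end{equation}

\textbf{Step 4}, a distance estimate. Let $u=\cosh d(o,\cdot)$, where $o$ is an interior point of $Q$. Then $\nabla^2u=uI$. Apply \eqref{E-out} to $\chi=1$ and to $\nabla u$, cut off outside a neighborhood of $Q$. This gives
\[
\int u\tr d\mathcal N\le\int_{\partial Q}\partial_\nu u=n\int_Qu=n\int u\,d\mu .
\]
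Since $\mathcal N\ge I\mu$, we conclude that $\mathcal N=I\mu$. For $Z$ supported in the interior of $Q$, inequality \eqref{E-out} now gives
\[
\int_QT\chi\,\dv Z\le\sup|\nabla\chi|\int_Q|Z| .
\]
By approximation, $T$ therefore sends Lipschitz functions on $P$ to Lipschitz functions on $Q$ without increasing the Lipschitz constant. By \eqref{E-face} and \eqref{E-label}, the image of $(d_P(\cdot,F_i)-\kappa)_+$ under $T$ vanishes on $F_i'$.

Let $v$ be a vertex of $P$ and put $\chi_v=d_P(\cdot,v)$. We have $\chi_v\le C\sum_{F_i\ni v}d_P(\cdot,F_i)$, with $C$ depending only on $(P,g)$. Hence $T\chi_v(v')\le C\kappa$, after increasing $C$. Since $\chi_{v_1}+\chi_{v_2}\ge d_P(v_1,v_2)$,
\[
d_P(v_1,v_2)\le T\chi_{v_1}(v_2')+T\chi_{v_2}(v_2')\le d_Q(v_1',v_2')+2C\kappa .
\]
As $\kappa$ is arbitrary, the proposition is proved.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{T-A}}]
In the Klein model, $P$ and $Q$ are Riemannian polytopes with totally geodesic facets and scalar curvature $-n(n-1)$. Applying Theorem~\ref{T-B} in both directions gives $\Vol(P)=\Vol(Q)$. We may assume $\Area(\partial P)\le\Area(\partial Q)$. By Proposition~\ref{P-eq} the areas are equal, so that proposition also applies in both directions. Thus the bijection between the vertex sets preserves all distances. It extends to an isometry of $\Hn$, which maps each face of $P$, being the convex hull of its vertices, onto the corresponding face of $Q$.
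\end{proof}

\section{Some questions}\label{S-6}
We treated equality in Theorem~\ref{T-B} only as far as Theorem~\ref{T-A} requires. Does $\Vol(P,g)=\Vol(Q)$ always imply that $(P,g)$ is isometric to $Q$? A first step would be to remove the hypothesis on areas from Proposition~\ref{P-eq}.

The existence problem raised in \cite[Remark~1.9]{Z1}, which asks for a description of all dihedral angles occurring in a combinatorial class, is not solved here. Theorem~\ref{T-A} identifies this set with the space of polytopes of that class up to isometry.

The double of a polytope is a cone-manifold with cone angles less than $2\pi$, and Stoker's problem makes sense for all such cone-manifolds~\cite{MM}. Our argument uses the exterior of $Q$ through Lemma~\ref{L-Y}, and we do not know what should replace it in that setting.

\section{Appendix}
We record the results quoted in the proofs. The first is a special case of the solvability of the Dirichlet problem for Monge-Amp\`ere equations on Riemannian manifolds \cite{AZ,Gu}. On the ball $B(o,R)$, a large multiple of $\cosh d(o,\cdot)-\cosh R$ is a strictly convex subsolution.

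\begin{theorem}\label{T-MA}
Let $D\subset\Hn$ be a closed ball and let $\phi\in C^\infty(D)$ be positive. There is a unique $u\in C^\infty(D)$ with $\nabla^2u>0$, $\det\nabla^2u=\phi$ and $u|_{\partial D}=0$.
\end{theorem}

The second combines the area formula~\cite{MMi} and the weak continuity of Jacobians~\cite{Res}.

\begin{theorem}\label{T-Sob}
Let $p>n$ and $\varphi\in W^{1,p}(P,\Hn)$. For every measurable $X\subset P$, the set $\varphi(X)$ is measurable, and $\int_{\varphi(X)}\phi\le\int_X\phi(\varphi)|\det d\varphi|$ for all Borel functions $\phi\ge0$. If $\varphi_j\to\varphi$ weakly in $W^{1,p}$, then $\det d\varphi_j\to\det d\varphi$ weakly in $L^{p/n}$.
\end{theorem}

The last collects standard facts from \cite[Chaps.~II.1--II.3]{BH}.

\begin{theorem}\label{T-CAT}
Complete simply connected manifolds of non-positive curvature are CAT(0), and so are their complete pointed Gromov-Hausdorff limits. In a CAT(0) space, geodesics are unique and depend continuously on their endpoints, and the distance is jointly convex. If the space is a Riemannian manifold near $y$, let $\log_yz$ be the initial velocity of the geodesic from $y$ to $z$, parametrized on $[0,1]$. Then $\log_y$ is $1$-Lipschitz, and $\nabla_y\frac12d(y,z)^2=-\log_yz$.
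\end{theorem}

\begin{thebibliography}{99}\small
\bibitem{An} E. M. Andreev, On convex polyhedra in Lobachevskii spaces, Mat. Sb. 81 (1970).
\bibitem{AZ} A. Atallah, C. Zuily, Monge-Amp\`ere equations relative to a Riemannian metric, Trans. Amer. Math. Soc. 349 (1997).
\bibitem{BB} X. Bao, F. Bonahon, Hyperideal polyhedra in hyperbolic 3-space, Bull. Soc. Math. France 130 (2002).
\bibitem{Be} G. Belletti, The volume conjecture for polyhedra implies the Stoker conjecture, Geom. Dedicata 217 (2023).
\bibitem{BCG} G. Besson, G. Courtois, S. Gallot, Entropies et rigidit\'es des espaces localement sym\'etriques de courbure strictement n\'egative, Geom. Funct. Anal. 5 (1995).
\bibitem{Bo} F. Bonsante, Flat spacetimes with compact hyperbolic Cauchy surfaces, J. Differential Geom. 69 (2005).
\bibitem{Br} S. Brendle, Scalar curvature rigidity of convex polytopes, Invent. Math. 235 (2024).
\bibitem{BH} M. Bridson, A. Haefliger, Metric spaces of non-positive curvature, Springer, 1999.
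\bibitem{CZ} S. Cecchini, R. Zeidler, Scalar and mean curvature comparison via the Dirac operator, Geom. Topol. 28 (2024).
\bibitem{CE} D. Cordero-Erausquin, Some applications of mass transport to Gaussian-type inequalities, Arch. Ration. Mech. Anal. 161 (2002).
\bibitem{Gr} M. Gromov, Four lectures on scalar curvature, arXiv:1908.10612.
\bibitem{Gu} B. Guan, The Dirichlet problem for Monge-Amp\`ere equations in non-convex domains and spacelike hypersurfaces of constant Gauss curvature, Trans. Amer. Math. Soc. 350 (1998).
\bibitem{Li} C. Li, A polyhedron comparison theorem for 3-manifolds with positive scalar curvature, Invent. Math. 219 (2020).
\bibitem{MMi} M. Marcus, V. J. Mizel, Transformations by functions in Sobolev spaces and lower semicontinuity for parametric variational problems, Bull. Amer. Math. Soc. 79 (1973).
\bibitem{MM} R. Mazzeo, G. Montcouquiol, Infinitesimal rigidity of cone-manifolds and the Stoker problem for hyperbolic and Euclidean polyhedra, J. Differential Geom. 87 (2011).
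\bibitem{Mo} G. Montcouquiol, Deformations of hyperbolic convex polyhedra and cone-3-manifolds, arXiv:0903.4743.
\bibitem{Re} R. C. Reilly, On the Hessian of a function and the curvatures of its graph, Michigan Math. J. 20 (1973).
\bibitem{Res} Yu. G. Reshetnyak, Space mappings with bounded distortion, Amer. Math. Soc., 1989.
\bibitem{RG} J. Richter-Gebert, Realization spaces of polytopes, Lecture Notes in Math. 1643, Springer, 1996.
\bibitem{Ri} I. Rivin, A characterization of ideal polyhedra in hyperbolic 3-space, Ann. of Math. 143 (1996).
\bibitem{RH} I. Rivin, C. D. Hodgson, A characterization of compact convex polyhedra in hyperbolic 3-space, Invent. Math. 111 (1993).
\bibitem{Sc} J.-M. Schlenker, Dihedral angles of convex polyhedra, Discrete Comput. Geom. 23 (2000).
\bibitem{Sch} R. Schoen, Variational theory for the total scalar curvature functional for Riemannian metrics and related topics, in Lecture Notes in Math. 1365, Springer, 1989.
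\bibitem{Se} D. Serre, Divergence-free positive symmetric tensors and fluid dynamics, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 35 (2018).
\bibitem{St} J. J. Stoker, Geometrical problems concerning polyhedra in the large, Comm. Pure Appl. Math. 21 (1968).
\bibitem{Th} W. Thurston, The geometry and topology of three-manifolds, Princeton lecture notes.
\bibitem{WX} J. Wang, Z. Xie, On Gromov's flat corner domination conjecture and Stoker's conjecture, arXiv:2203.09511.
\bibitem{WXY} J. Wang, Z. Xie, G. Yu, Gromov's dihedral rigidity conjecture in dimension three, arXiv:2606.30130.
\bibitem{We} H. Weiss, The deformation theory of hyperbolic cone-3-manifolds with cone-angles less than $2\pi$, Geom. Topol. 17 (2013).
\bibitem{Wi} M. Winter, A short polyhedral proof of the infinitesimal Stoker conjecture, arXiv:2609.14645.
\bibitem{Z1} Z. Zhou, Producing circle patterns via configurations, arXiv:2010.13076.
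\bibitem{Z2} Z. Zhou, Generalizing Andreev's Theorem via circle patterns, arXiv:2308.14386.
\end{thebibliography}
\end{document}
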